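\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,algorithm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde O}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Solving D-Optimal Design to High Accuracy\\ in Nearly Matrix-Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized method for the D-optimal design problem with $m$ design points, and hence for the minimum-volume ellipsoid enclosing $m$ points and the John ellipsoid of a symmetric polytope. On every instance, it reaches Frank-Wolfe gap $\varepsilon$ in $O(m^{2.38}\,\mathrm{polylog}(1/\varepsilon))$ arithmetic operations. No facial distance or other condition number enters this bound. The previous bound of this kind, $O(m^{3.5}\ln(m/\varepsilon))$, is due to Khachiyan (1996), and fast matrix multiplication lowers its exponent only to about $2.87$. With classical matrix multiplication our method needs $O(m^3\,\mathrm{polylog}(m/\varepsilon))$ operations, which is the cost of a single Newton step up to logarithmic factors. The method follows a weighted central path with about $m^{1/3}$ long steps, each computed by sampling from an entrywise approximation of the inverse Newton matrix.
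\end{abstract}

\section{Introduction}

We study the arithmetic complexity of the D-optimal design problem
\begin{equation}
{\min}_{x\in\Delta_m}\; -\ln\det M(x),\qquad M(x):=\textstyle\sum_{i=1}^m x_ia_ia_i^\top. \tag{DOpt}\label{eq:dopt}
\end{equation}
Here $\Delta_m$ is the unit simplex and the points $a_1,\dots,a_m$ span $\R^n$, so that $m\ge n$. Put $\tau_i(x):=a_i^\top M(x)^{-1}a_i$. The Frank-Wolfe (FW) gap at $x$ is
\[
G(x):={\max}_i\;\tau_i(x)-n,
\]
and it bounds the objective gap from above.

The FW gap is also a geometric certificate. If $G(x)\le\varepsilon$, then $\{y:y^\top M(x)^{-1}y\le n+\varepsilon\}$ contains all the points $\pm a_i$, and its volume is within a factor $e^{\varepsilon/2}$ of the least possible. Its polar approximates the John ellipsoid of $\{y:|a_i^\top y|\le1\ \forall i\}$ within the same factor. The enclosing ellipsoid with a free center reduces to \eqref{eq:dopt} in dimension $n+1$. See Todd~\cite{Todd} for these facts.

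\subsection{Motivation: The Cost of High Accuracy}

The away-step FW method is the standard way to solve \eqref{eq:dopt} accurately. Ahipasaoglu, Sun and Todd~\cite{AST} proved that it converges linearly near the optimum. Zhao~\cite{Zhao} proved global linear convergence, for this problem and for logarithmically-homogeneous barriers over polytopes in general. His rate is governed by a facial-distance constant of the instance. Constants of this type can be exponentially small, even for random polytopes~\cite{RS}. So a basic question remains: \emph{how much work does high accuracy require, in terms of the size of the problem alone?}

The best answer known to us comes from interior-point methods (IPMs). They take $O(\sqrt m\ln(m/\varepsilon))$ Newton steps, each of which solves an $m\times m$ system. This gives Khachiyan's bound $O(m^{3.5}\ln(m/\varepsilon))$~\cite{Kha}, or about $m^{\omega+1/2}$ when square matrices are multiplied with exponent $\omega$. For linear programming, the factor $\sqrt m$ has been removed by maintaining the inverse Newton matrix~\cite{Kar,Vai,CLS}. Two obstacles prevent a direct use of that technique here.
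\begin{enumerate}[label=\roman*)]
\item The Hessian has entries $(a_i^\top M(x)^{-1}a_j)^2$. Changing one coordinate of $x$ can change it by a matrix of rank $n$, so low-rank update formulas do not apply.
\item When $m=O(n)$, even the gradient costs a full matrix inversion.
\end{enumerate}

\subsection{Related Work}

First-order methods for \eqref{eq:dopt} with condition-free guarantees have costs polynomial in $1/\varepsilon$. They include the FW method~\cite{Kha,ZF}, the relatively smooth gradient method~\cite{BBT,LFN}, and the multiplicative method of Cohen et al.~\cite{CCLY}, which Woodruff and Yasuda~\cite{WY} sped up by lazy updates. Li et al.~\cite{Li} recently obtained high-accuracy guarantees that involve instance-dependent quantities. IPMs for extremal ellipsoids were developed in~\cite{NN,KT,Kha,Ans}. General cutting-plane methods~\cite{JLSW} have overhead of order $m^3$ in the weights $x$, or $n^6$ in the ellipsoid.

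The closest results are the matrix-multiplication-time IPMs for linear programs and separable problems~\cite{CLS,LSZ,vdB}, and the IPMs for semidefinite programs in~\cite{JKLPS,HJSTZ}. The former use diagonal barrier Hessians, or blocks of constant size. The latter update the slack matrix by low-rank corrections, as we do, but their bounds do not yield ours.

We use several known tools. These are the dyadic update schedule of~\cite{CLS,LV}, the randomized range finder~\cite{HMT}, the balancing preconditioner~\cite{Man}, and the sampling algorithm for matrix games~\cite{GK}. Our entrywise estimates combine Hutch++~\cite{MMMW,BN} with dynamic trace estimation~\cite{DM,WZZ}. Lemma~\ref{lem:stable} is in the spirit of strong self-concordance~\cite{LLV}. Our neighborhood of the central path resembles that of Ai and Zhang~\cite{AZ}, and our warm start averages the method of~\cite{BBT,LFN} as in~\cite{CCLY}.

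\subsection{Main Contributions}

Let $\omega(y)$ be the exponent of multiplying an $m\times m$ matrix by an $m\times m^y$ matrix, so that $\omega=\omega(1)$. It is known that $\omega<2.372$~\cite{VXXZ} and $\omega(1/2)<2.0442$~\cite{LU}.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, for any spanning points $a_1,\dots,a_m\in\R^n$ and any $\varepsilon\in(0,1)$, returns $x\in\Delta_m$ with $G(x)\le\varepsilon$, with probability at least $1-1/(2m)$, using
\[
m^{\max\{\omega,\;1/3+\omega(1/2)\}+o(1)}\,\mathrm{polylog}(1/\varepsilon)=O\big(m^{2.38}\,\mathrm{polylog}(2/\varepsilon)\big)
\]
arithmetic operations. With classical matrix multiplication it uses $O(m^3\,\mathrm{polylog}(2m/\varepsilon))$ operations.
\end{theorem}

The proof has three new ingredients.

First, we design a primal-dual step that is about $m^{1/6}$ times longer than a standard short step (Theorem~\ref{thm:II}). It solves a monotone complementarity problem whose solution has small $\ell_1$-norm. Consequently, it needs only an \emph{entrywise} approximation of the inverse Newton matrix.

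Second, we show that the Newton matrix moves slowly in a relative Frobenius norm, even though its changes have high rank (Lemma~\ref{lem:stable}). This removes obstacle i).

Third, we show that the gradient and the inverse Newton matrix can both be tracked to the required accuracy with about $m^{1/2}$ simultaneous matrix-vector products per step (Section~\ref{sec:cost}). This removes obstacle ii).

The theorem has some limits. Its exponent, $2.378$ with the bounds above, is slightly larger than $2.372$. For $m$ far above $n^2$, methods whose cost is linear in $m$ are preferable. We count operations in exact real arithmetic, and we make no claim about bit complexity or practical speed.

\section{Preliminaries}

\noindent{\bf Conventions.} Arithmetic operations, comparisons, elementary functions and random samples have unit cost. We fix
\[
k:=m^{1/6},\qquad \delta:=10^{-3},\qquad \mu_0:=\delta^4/k^2,\qquad L:=2+\ln(m/\varepsilon).
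\]
The notation $\tO$ hides powers of $L$. ``With high probability'' means with probability at least $1-e^{-cL}$, for a constant $c$ that we may choose. Products, quotients, logarithms and inequalities of vectors are entrywise, and $\circ$ is the entrywise product of matrices. The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices, and $\|\cdot\|_{\max}$ is the largest absolute entry. For a symmetric matrix $Z$ and $d>0$, we write
\[
Z[d]:=\Diag(d)^{1/2}Z\Diag(d)^{1/2}.
\]

\noindent{\bf Matrix multiplication.} Let $\MM(r)\ge m^2$ bound the cost of a matrix product with dimensions $m,m,r$ in any order, and of Gaussian elimination on an $m\times r$ matrix~\cite{IMH}. A product with $br$ columns costs at most $b\,\MM(r)$. Define
\begin{equation}\label{eq:T}
\cT:=k^2\,\MM(k^3)+{\max}_{k\le\varrho\le\sqrt m}\;(\sqrt m/\varrho)\,\MM(\varrho^2).
\end{equation}
Classical multiplication gives $\cT=O(m^3)$. For $\varrho=m^y$, the second term has exponent $\frac12-y+\omega(2y)$. This is convex in $y$~\cite{LR}, so it is largest at $y=\frac16$ or $y=\frac12$. Hence $\cT\le m^{\max\{\omega,1/3+\omega(1/2)\}+o(1)}$, and it suffices to prove the bound $\tO(\cT)$.

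\medskip\noindent{\bf The homogeneous problem.} Let $A$ have rows $a_i^\top$. A linear change of variables, which leaves every $\tau_i$ unchanged, makes $A^\top A=I$. For $w\ge0$ with $M(w)\succ0$, define
\[
F(w):=\one^\top w-\ln\det M(w),\qquad P(w):=(AM(w)^{-1}A^\top)[w].
\]
Then $\nabla F=\one-\tau$, and each $\tau_i$ is convex. The matrix $P(w)$ is an orthogonal projector of rank $n$ with diagonal $\sigma(w):=w\,\tau(w)$. In particular $\ip{w}{\nabla F(w)}=\one^\top w-n$. A minimizer $w^*$ of $F$ satisfies $w^*=\sigma(w^*)\le\one$. Thus $F^*:=F(w^*)\ge0$, while $F(\one)=m$.

\medskip\noindent{\bf Distances.} For $X,X'\succ0$, let $\dist(X,X')$ be the Euclidean norm of the vector of logarithms of the eigenvalues of $X^{-1}X'$. This is a metric, and it is invariant under inversion. It is at most $\int\|X_\lambda^{-1/2}\dot X_\lambda X_\lambda^{-1/2}\|_F\,d\lambda$ for any smooth path from $X$ to $X'$~\cite[Chapter~6]{Bha}.

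\begin{lemma}\label{lem:compare}
Let $d,d'\in\R^m_{++}$, and let $d^-$ be their entrywise minimum.
\begin{enumerate}[label=(\roman*)]
\item $\dist(M(d),M(d'))\le\|\ln d-\ln d'\|$.
\item $\|Z[d]-Z[d^-]\|_F\le\|Z[d]\|\,\|\ln d-\ln d'\|$ for every symmetric $Z$.
\item If $X,X'\succ0$, and both $(VXV^\top)[d]$ and $(VX'V^\top)[d']$ have norm at most $b$, then
\[
\|(V(X-X')V^\top)[d^-]\|_F\le b\dist(X,X').
\]
\end{enumerate}
\end{lemma}
\begin{proof} See Appendix~\ref{app:compare}. \end{proof}

\section{A Two-Phase Method for Solving \eqref{eq:dopt}}

The method consists of Algorithms~\ref{alg:I} and~\ref{alg:II}. They state what has to be computed and how accurately. Section~\ref{sec:conv} proves that any computation meeting these specifications succeeds. Section~\ref{sec:cost} shows how to meet them cheaply.

\begin{algorithm}[t]
\caption{Warm start}\label{alg:I}
{\bf Input}: $w^0:=\one$ and $T_0:=\lceil16/\mu_0\rceil$.\\
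{\bf For $j=0,\dots,T_0-1$}:
\begin{enumerate}[nosep]
\item Obtain $\tilde\sigma^j$ with $\|\tilde\sigma^j-\sigma(w^j)\|_\infty\le\mu_0$.
\item Set $b^j:=w^j-\tilde\sigma^j-3\mu_0\one$ and $w^{j+1}:=w^j/(\one+b^j/8)$.
\end{enumerate}
{\bf Output}: $w:=T_0^{-1}\sum_{j<T_0}w^j$, \ $s:=\nabla F(w)$, \ $v:=ws/\mu_0$ \ and \ $\nu:=\one^\top v$.
\end{algorithm}

\begin{algorithm}[t]
\caption{Long-step path following}\label{alg:II}
{\bf Input}: $w,s,v,\nu$ from Algorithm~\ref{alg:I}, $\mu:=\mu_0$ and $\theta:=\delta k/\sqrt\nu$.\\
{\bf While $\mu>\delta\varepsilon^2/(m^2\nu)$}:
\begin{enumerate}
\item With $M:=M(w)$, obtain a symmetric matrix $C$ and a vector $\tilde g$ such that
\[
(1-\sqrt\mu)M^{-1}\preceq C\preceq(1+\sqrt\mu)M^{-1},\qquad|\tilde g-\nabla F(w)|\le\theta s/4.
\]
\item Define $u:=ws/\mu$, \ $r:=v/u-\one$, \ $\xi:=w(\tilde g-s)/\mu$, and
\[
Q:=(ACA^\top)[w],\qquad H:=(Q\circ Q)/\mu,\qquad \Pi:=(H+\Diag(u))^{-1}.
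\]
For $z=(p,q)\in\R^m\times\R^m$, define
\[
h:=\Pi(ur-\xi+p+q),\quad \zeta:=(\xi+Hh)/u,\quad \Phi(z):=\big(\zeta-q/u+\tfrac12\one,\;h+\tfrac12\one\big).
\]
\item Find $z\in\cZ:=\{z\ge0:\|z\|_1\le8k^2\}$ such that
\begin{equation}\label{eq:VI}
\ip{\Phi(z)}{z-z'}\le\delta k^2\qquad\forall\,z'\in\cZ.
\end{equation}
\item With $h$ and $\zeta$ evaluated at $z$, set $w\leftarrow w(\one+h/4)$, \ $s\leftarrow s(\one+\zeta/4)$ \ and \ $\mu\leftarrow\mu/(1+\theta)$.
\end{enumerate}
{\bf Output}: $x:=w/\one^\top w$.
\end{algorithm}

\subsection{Some Remarks About Algorithm~\ref{alg:II}}

The algorithm follows the path $w\,\nabla F(w)=\mu v$, and $s$ is a running approximation of $\nabla F(w)$. For $z=0$, the pair $(h,\zeta)$ is the usual primal-dual Newton direction, written as relative changes of $w$ and $s$.

Since $\theta$ is $k$ times the usual decrement, up to a constant, the Newton direction may leave the positive orthant. The multipliers $p$ and $q$ prevent this by approximately enforcing $\zeta\ge-\frac12\one$ and $h\ge-\frac12\one$. We will see that their total mass is only $O(k^2)$.

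The warm start is needed because one step changes $M(w)$ by about $k\sqrt\mu$ in relative Frobenius norm. The quadratic model of $\ln\det$ is therefore reliable only when $k\sqrt\mu$ is small.

\section{Convergence of the Method}\label{sec:conv}

\begin{theorem}[Warm start]\label{thm:I}
In Algorithm~\ref{alg:I}, we have $\mu_0\one\le w^j\le2\cdot\one$ for all $j$, and
\[
\textstyle\sum_j\|\ln w^{j+1}-\ln w^j\|=\tO(\sqrt m).
\]
The output satisfies $v\ge\one$ and $m\le\nu=O(mL)$.
\end{theorem}

To measure centrality in Algorithm~\ref{alg:II}, let $\psi(t):=t-1-\ln t$ and $\Gamma:=\sum_iv_i\psi(u_i/v_i)$.

\begin{theorem}[Path following]\label{thm:II}
At the start of every iteration of Algorithm~\ref{alg:II}, and at termination, the following hold.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} $u\ge v/2$ and $\Gamma\le k^2$.
\item\label{I2} $\nabla F(w)-s=\diag(AYA^\top)+e$, where $Y$ is symmetric, $\|M^{1/2}YM^{1/2}\|_F\le\delta k\sqrt\mu$ and $|e|\le\theta s$.
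\end{enumerate}
Consecutive iterates satisfy
\begin{equation}\label{eq:move}
\|\ln w^+-\ln w\|+\|\ln s^+-\ln s\|=O(k),\qquad\dist(M,M^+)\le2k\sqrt\mu.
\end{equation}
Moreover, $\mu/4\le w_i=O(mL)$ and $\tau_i(w)\le2$ throughout. The algorithm stops after $\tO(k^2)$ iterations, and $G(x)\le\varepsilon$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:I}}

We have
\begin{equation}\label{eq:bd}
w^j\,\nabla F(w^j)=w^j-\sigma(w^j)=b^j+d^j,\qquad 2\mu_0\one\le d^j\le4\mu_0\one.
\end{equation}
If $0<w^j\le2\cdot\one$, then the entries of $\one+b^j/8$ lie in $[13/16,5/4]$. A coordinate below $2\mu_0$ cannot decrease, and a coordinate above $3/2$ cannot increase. The bounds on $w^j$ follow by induction.

Write $w^{j+1}=w^j(\one+h^j)$. Then $\|h^j\|_\infty\le1/4$ and $b^j=-8h^j(\one+b^j/8)$. The matrix $M(w^j)^{-1/2}(M(w^{j+1})-M(w^j))M(w^j)^{-1/2}$ has spectral norm at most $1/4$ and Frobenius norm at most $\|h^j\|$. Since $t-\ln(1+t)\le t^2$ for $t\ge-1/2$, we get
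\begin{equation}\label{eq:descent}
F(w^{j+1})-F(w^j)\le\ip{b^j+d^j}{h^j}+\|h^j\|^2\le-4\|h^j\|^2+4m\mu_0^2.
\end{equation}
In particular, $\sum_j\|h^j\|^2=O(m)$.

Fix $J\le T_0$. Summing $\one/w^{j+1}-\one/w^j=b^j/(8w^j)$ and using \eqref{eq:bd} gives
\begin{equation}\label{eq:tel1}
\textstyle\sum_{j<J}\nabla F(w^j)\ge-8\cdot\one+2\mu_0\sum_{j<J}\one/w^j.
\end{equation}
Also $b^j_i/8\le\ln(w_i^j/w_i^{j+1})+4(h_i^j)^2$. Summing this and using \eqref{eq:bd} gives
\begin{equation}\label{eq:tel2}
\textstyle\sum_{j<J}\ip{w^j}{\nabla F(w^j)}\le8m\ln(1/\mu_0)+O(m)+4Jm\mu_0=O(mL).
\end{equation}

By convexity, \eqref{eq:tel1} and \eqref{eq:tel2},
\[
\textstyle\sum_{j<J}(F(w^j)-F^*)\le\sum_{j<J}\ip{\nabla F(w^j)}{w^j-w^*}=O(mL).
\]
So some $j<J$ has $F(w^j)-F^*=O(mL/J)$. Summing \eqref{eq:descent} from that index, and noting that $J\mu_0=O(1)$, we get $\sum_{J\le j<\min\{2J,T_0\}}\|h^j\|^2=O(mL/J)$. By Cauchy--Schwarz, these steps have total length $O(\sqrt{mL})$. Taking $J=1,2,4,\dots$ proves the length bound.

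Finally, $\nabla_iF$ is concave and $1/w_i$ is convex. So \eqref{eq:tel1} with $J=T_0$ gives, for the average $w$,
\[
w_i\nabla_iF(w)\ge2\mu_0-8w_i/T_0\ge\mu_0.
\]
Thus $v\ge\one$. Since $\ip{w}{\nabla F(w)}$ is affine in $w$, \eqref{eq:tel2} gives $\nu\mu_0=O(mL/T_0)$, that is, $\nu=O(mL)$. \qed

\subsection{A Useful Lemma}

Note that $\theta\le\delta$ and $\sqrt\mu\le k\sqrt\mu\le\delta^2$. Put $R:=\sum_iu_ir_i^2$. For $t\ge1/2$, we have $\psi(t)\le(t-1)^2/t\le3\psi(t)$ and $t\le2\psi(t)+2$. Hence \ref{I1} implies
\begin{equation}\label{eq:R}
\Gamma\le R\le3k^2,\qquad \one^\top u\le4\nu.
\end{equation}
For $z=(p,q)\ge0$, define $h':=h-p/u$ and $\zeta':=\zeta-q/u$. The definitions of $h$ and $\zeta$ give $h'+\zeta'=r$. Also define
\[
J:=h^\top Hh,\qquad S:=\textstyle\sum_iu_i(h_i'-\zeta_i')^2,\qquad\Xi:=J+\frac14S+\frac12\|z\|_1.
\]

\begin{lemma}\label{lem:energy}
Suppose that \ref{I1} and \ref{I2} hold. For every $z\ge0$,
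\begin{equation}\label{eq:energy}
\ip{\Phi(z)}{z}=\Xi-R/4+\ip{\xi}{h},\qquad|\ip{\xi}{h}|\le\delta(4\Xi+7k^2).
\end{equation}
In particular, $\ip{\Phi(z)}{z}\ge\Xi/2-k^2$. If $z$ satisfies \eqref{eq:VI}, then
\begin{equation}\label{eq:sol}
\Xi\le\min\{3k^2,\;R/4+20\delta k^2\},\qquad|\ip{\xi}{h}|\le19\delta k^2,\qquad h\ge-\tfrac34\one,\quad\zeta\ge\zeta'\ge-\tfrac34\one.
\end{equation}
\end{lemma}

\begin{proof}
Entrywise, $p\zeta'+qh=u(h\zeta-h'\zeta')$ and $-4h'\zeta'=(h'-\zeta')^2-r^2$. Moreover,
\begin{equation}\label{eq:hz}
\textstyle\sum_iu_ih_i\zeta_i=J+\ip{\xi}{h}.
\end{equation}
These give the identity in \eqref{eq:energy}.

By \ref{I2} and Step~1, $\xi_i=w_ia_i^\top Ya_i/\mu+e_i'$ with $|e'|\le2\theta u$. Let $N:=\sum_iw_ih_ia_ia_i^\top$. Then $\|C^{1/2}NC^{1/2}\|_F^2=\mu J$ and $\|C^{-1/2}YC^{-1/2}\|_F\le2\delta k\sqrt\mu$. So the first part of $\xi$ contributes $|\tr(YN)|/\mu\le2\delta k\sqrt J$ to $|\ip{\xi}{h}|$.

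For the second part, note that
\begin{equation}\label{eq:sq}
\textstyle\sum_iu_i(h_i'^2+\zeta_i'^2)=(R+S)/2.
\end{equation}
By \eqref{eq:R} and Cauchy--Schwarz,
\[
|\ip{e'}{h}|\le2\theta\textstyle\sum_iu_i|h_i'|+2\theta\|z\|_1\le3\delta k\sqrt{R+S}+2\delta\|z\|_1.
\]
Adding the two parts gives $|\ip{\xi}{h}|\le\delta(J+S+2\|z\|_1+7k^2)\le\delta(4\Xi+7k^2)$. The lower bound on $\ip{\Phi(z)}{z}$ follows from $R\le3k^2$.

Now let $z$ satisfy \eqref{eq:VI}. Taking $z'=0$ gives $\ip{\Phi(z)}{z}\le\delta k^2$. Hence $\Xi\le3k^2$, and \eqref{eq:energy} gives the remaining bounds on $\ip{\xi}{h}$ and $\Xi$. Taking $z'$ to be $8k^2$ times a unit vector shows that every entry of $\Phi(z)$ is at least $-(1+\delta)/8$. This gives the bounds on $h$ and $\zeta'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:II}}

Initially $u=v$ and $s=\nabla F(w)$, so both invariants hold. Suppose that they hold at the start of an iteration.

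\medskip\noindent\underline{Invariant \ref{I1}.} Before $\mu$ is updated, $u$ becomes $\hat u=u(\one+h/4)(\one+\zeta/4)$. Fix $i$ and put $t=u_i/v_i\ge1/2$. By \eqref{eq:sol}, the factors $1+h_i/4$ and $1+\zeta_i/4$ are at least $13/16$. Their sum is at least $2+r_i/4=7/4+1/(4t)$. Therefore
\[
\hat u_i/v_i\ge t\cdot\tfrac{13}{16}\big(\tfrac{15}{16}+\tfrac1{4t}\big)\ge\tfrac{299}{512}>\tfrac12.
\]

Next, we have $\ln(1+h_i/4)\ge h_i'/4-h_i'^2/16$. For $h_i'\ge-2$ this holds because $h_i\ge h_i'$. For $h_i'<-2$ it holds because the left side exceeds $-1/2$. The same bound holds for $\zeta$. Let $\hat\Gamma$ be the value of $\Gamma$ at $\hat u$. We use $h+\zeta=r+(p+q)/u$, the identity $\sum_i(u_i-v_i)r_i=-R$, the bound $v\le2u$, and \eqref{eq:hz}--\eqref{eq:sq}. They give
\begin{align*}
\hat\Gamma-\Gamma&\le\tfrac14\textstyle\sum_iu_i(h_i+\zeta_i)+\frac1{16}\sum_iu_ih_i\zeta_i-\frac14\sum_iv_ir_i+\frac1{16}\sum_iv_i(h_i'^2+\zeta_i'^2)\\
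&\le-\tfrac14R+\tfrac14\|z\|_1+\tfrac1{16}\big(J+\ip{\xi}{h}+R+S\big)\\
&\le-\tfrac3{16}R+\tfrac12\Xi+\tfrac1{16}\ip{\xi}{h}\;\le\;-\tfrac1{16}R+12\delta k^2,
\end{align*}
where the last step uses \eqref{eq:sol}. Since $R\ge\Gamma$, we get $\hat\Gamma\le(15/16+12\delta)k^2$. In particular, \eqref{eq:R} holds for $\hat u$.

The update of $\mu$ multiplies $\hat u$ by $1+\theta$. This increases $\Gamma$ by
\[
\theta\one^\top\hat u-\nu\ln(1+\theta)\le\theta\one^\top(\hat u-v)+\nu\theta^2\le\theta\sqrt{4\nu}\sqrt{3k^2}+\delta^2k^2\le5\delta k^2.
\]
Thus $\Gamma^+\le(15/16+17\delta)k^2<k^2$.

\medskip\noindent\underline{Movement.} Since $h\ge-\frac34\one$ and $h=h'+p/u$, we have $|\ln(1+h_i/4)|\le|h_i'|+\sqrt{p_i/u_i}$. The analogous bound holds for $\zeta$. Now $u\ge\one/2$, \eqref{eq:sq} and $\Xi\le3k^2$ give the first bound in \eqref{eq:move}. Let $D:=M^+-M=N/4$. Then
\[
d:=\|M^{-1/2}DM^{-1/2}\|_F\le\tfrac12\sqrt{\mu J}\le k\sqrt\mu\le\delta^2,
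\]
which gives the second bound.

\medskip\noindent\underline{Invariant \ref{I2}.} The definition of $\zeta$ gives $s^+=\frac34s+\frac14\tilde g+\diag(ACDCA^\top)$. Hence $\nabla F(w^+)-s^+=\diag(AY^+A^\top)+e^+$, where
\[
Y^+:=\tfrac34Y+\big(M^{-1}-(M+D)^{-1}-CDC\big),\qquad e^+:=\tfrac34e+\tfrac14(\nabla F(w)-\tilde g).
\]
We have $|e^+|\le\frac{13}{16}\theta s\le\theta s^+$. After conjugation by $M^{1/2}$, the term in parentheses has Frobenius norm at most $2d^2+3\sqrt\mu\,d\le5\delta^2k\sqrt\mu$. Since $M^+\preceq(1+\delta^2)M$,
\[
\|(M^+)^{1/2}Y^+(M^+)^{1/2}\|_F\le(1+\delta^2)(\tfrac34+5\delta)\,\delta k\sqrt\mu\le\delta k\sqrt{\mu/(1+\theta)}.
\]

\medskip\noindent\underline{Bounds and termination.} Put $\beta:=\delta k\sqrt\mu$. By \ref{I2}, $\tau_i=1-s_i-e_i-a_i^\top Ya_i$ and $|a_i^\top Ya_i|\le\beta\tau_i$. Therefore $\tau_i\le1+2\beta$ and $s_i\le2$, so that $w_i=\mu u_i/s_i\ge\mu/4$. Also
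\[
\one^\top w-n=\ip{w}{\nabla F(w)}\le2\ip{w}{s}+\tr(MY)\le8\nu\mu+n\beta.
\]
This gives $w_i=O(mL)$. Since $\tau_i(x)=(\one^\top w)\tau_i(w)$, it also gives $G(x)\le4n\beta+16\nu\mu$, which is at most $\varepsilon$ at termination. The number of iterations is $O(L/\theta)=\tO(k^2)$. \qed

\section{Arithmetic Complexity of the Method}\label{sec:cost}

We consider sequences indexed by $t=0,\dots,T$, where $T=\tO(k^2)$. For $t\ge1$, let $\ell_t$ be the largest power of two dividing $t$, and let $t^-:=t-\ell_t$. Iterating $t\mapsto t^-$ reaches $0$ in $O(\ln T)$ steps.

The sequences are revealed online and may depend on earlier random choices. We call a matrix \emph{accessible} if it can be multiplied by any block of $r\le m$ vectors in $\tO(\MM(r))$ operations.

\subsection{Four Useful Lemmas}

\begin{lemma}[Maintaining inverses]\label{lem:inverse}
Let $0<\eta\le1/4$. Let $K_0,\dots,K_T\succ0$ be accessible matrices of order at most $m$, with condition numbers $e^{O(L)}$ and $\dist(K_t,K_{t^-})=\tO(\eta\ell_tk)$. With high probability, and in $\tO(\cT)$ operations in total, we can compute explicit symmetric matrices $C_t$ with
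\[
(1-\eta)K_t^{-1}\preceq C_t\preceq(1+\eta)K_t^{-1},\qquad\dist(C_t,C_{t^-})=\tO(\eta\ell_tk).
\]
Within the same bound we can compute $VC_tV^\top$, for a fixed matrix $V$ with $m$ rows.
\end{lemma}
\begin{proof} See Appendix~\ref{app:inverse}. \end{proof}

\begin{lemma}[Entrywise tracking]\label{lem:track}
Let $E_0,\dots,E_T$ be accessible symmetric $m\times m$ matrices with $\|E_t-E_{t^-}\|_F=\tO(\ell_tk)$, and let $1/\gamma=\tO(k^2)$. With high probability, and in $\tO(\cT)$ operations in total, we can compute explicit matrices $\widetilde E_t$ with $\|\widetilde E_t-E_t\|_{\max}\le\gamma$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:track}. \end{proof}

The next lemma allows us to apply these tools to the Newton matrix
\[
K(w,s,C):=(ACA^\top)\circ(ACA^\top)+\Diag(s/w).
\]

\begin{lemma}[Stability of the Newton matrix]\label{lem:stable}
Let $w,s>0$ and $C\succ0$ satisfy $ws\ge\bar\mu\one/2$ and $\|(ACA^\top)[w]\|\le2$. Let $(w',s',C')$ satisfy the same conditions. Then
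\[
\dist\big(K(w,s,C),K(w',s',C')\big)\le\|\ln(s'/w')-\ln(s/w)\|+6\dist(C,C')/\sqrt{\bar\mu}.
\]
\end{lemma}

\begin{proof}
Write $C=UU^\top$ and $C'=U\Diag(e^{\gamma})U^\top$, so that $\|\gamma\|=\dist(C,C')$. For $\lambda\in[0,1]$, put
\[
w_\lambda=w^{1-\lambda}w'^\lambda,\qquad s_\lambda=s^{1-\lambda}s'^\lambda,\qquad C_\lambda=U\Diag(e^{\lambda\gamma})U^\top.
\]
Then $w_\lambda s_\lambda\ge\bar\mu\one/2$. By Hadamard's three-lines theorem, the norm of $\Diag(w_\lambda)^{1/2}AU\Diag(e^{\lambda\gamma/2})$ is log-convex in $\lambda$. Hence it is at most $\sqrt2$.

Fix $\lambda$ and drop it from the notation. Let $y_1,\dots,y_n$ be the columns of $AU\Diag(e^{\lambda\gamma/2})$, and let $B=\sum_jy_jy_j^\top$. The norm bound gives $\sum_iw_i(y_j)_i^2\le2$ and $w_iB_{ii}\le2$. Define
\[
E_j:=K^{-1/2}\big((y_jy_j^\top)\circ B\big)K^{-1/2}\succeq0.
\]
Then $\sum_jE_j\preceq I$. Since $K^{-1}\preceq\Diag(w/s)$,
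\[
\tr E_j\le\sum_i\frac{w_i(y_j)_i^2\cdot w_iB_{ii}}{w_is_i}\le\frac8{\bar\mu}.
\]
All the numbers $\tr(E_jE_l)$ are nonnegative, so
\[
\Big\|\sum_j\gamma_jE_j\Big\|_F^2\le\sum_{j,l}\frac{\gamma_j^2+\gamma_l^2}2\tr(E_jE_l)\le\sum_j\gamma_j^2\tr E_j\le\frac{8\|\gamma\|^2}{\bar\mu}.
\]
The derivative of $B\circ B$ contributes $2\sum_j\gamma_jE_j$ to $K^{-1/2}\dot KK^{-1/2}$. The derivative of $\Diag(s/w)$ contributes a matrix of Frobenius norm at most $\|\ln(s'/w')-\ln(s/w)\|$, because $\Diag(s/w)\preceq K$. Integrating over $\lambda$ proves the lemma.
\end{proof}

\begin{lemma}[Computing the step]\label{lem:step}
Suppose that \ref{I1} and \ref{I2} hold. Given $\Phi(0)$ and a matrix $\widetilde\Pi$ with $\|\widetilde\Pi-\Pi\|_{\max}\le\delta/(256k^2)$, we can find $z\in\cZ$ satisfying \eqref{eq:VI} in $O(mk^4L)=\tO(m^{5/3})$ operations, with high probability.
\end{lemma}

\begin{proof}
Since $\zeta'=r-h+p/u$, we have $\Phi(z)=\Phi(0)+\mathcal Kz$, where
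\[
\mathcal K=\begin{pmatrix}\Diag(u)^{-1}-\Pi&-\Pi\\ \Pi&\Pi\end{pmatrix}.
\]
As $0\preceq\Pi\preceq\Diag(u)^{-1}\preceq2I$, the symmetric part of $\mathcal K$ is positive semidefinite and $\|\mathcal K\|_{\max}\le2$. Lemma~\ref{lem:energy} at $z=0$ gives $S\le8k^2$, so $\|\Phi(0)\|_\infty=O(k)$ by \eqref{eq:sq}. Let $\widetilde{\mathcal K}$ be $\mathcal K$ with $\widetilde\Pi$ in place of $\Pi$.

Run the exponential weights algorithm for $T_1$ rounds on the $2m+1$ vertices of the simplex $\cZ$. In round $j$, let $z_j$ be the mean of the current distribution. Draw a vertex $\hat z_j$ from that distribution, and use the linear loss $f_j:=\Phi(0)+\widetilde{\mathcal K}\hat z_j$. This reads at most one column of $\widetilde{\mathcal K}$, so a round costs $O(m)$.

The losses are $O(k^4)$ on $\cZ$. The standard regret bound therefore gives
\[
T_1^{-1}\textstyle\sum_j\ip{f_j}{z_j-z'}=O(k^4\sqrt{L/T_1})\qquad\forall\,z'\in\cZ.
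\]
By Azuma's inequality at each vertex $z'$, with high probability the same bound holds with $f_j$ replaced by its conditional mean $\Phi(0)+\widetilde{\mathcal K}z_j$. Replacing $\widetilde{\mathcal K}$ by $\mathcal K$ adds at most $2(8k^2)^2\|\widetilde\Pi-\Pi\|_{\max}\le\delta k^2/2$. So a suitable $T_1=O(k^4L)$ gives $T_1^{-1}\sum_j\ip{\Phi(z_j)}{z_j-z'}\le\delta k^2$. The map $z\mapsto\ip{\Phi(z)}{z-z'}$ is convex, so the average of the $z_j$ satisfies \eqref{eq:VI}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first explain how linear systems are solved. Suppose that we have a matrix $C_t$ as in Lemma~\ref{lem:inverse}. Then $O(L)$ terms of the series $\sum_j(I-C_tK_t)^jC_t$ define an accessible symmetric matrix within relative error $e^{-cL}$ of $K_t^{-1}$, for any constant $c$. We use it in place of $K_t^{-1}$.

All the matrices below have norm $e^{O(L)}$, so the resulting errors are absorbed by the tracking tolerances. They are also harmless in Step~4 of Algorithm~\ref{alg:II}. Indeed, we compute $\zeta$ from the computed $h$, so the formulas for $Y^+$ and $e^+$ remain exact. The bounds proved for $h$, $\zeta$, $\hat u/v$, $\Gamma^+$ and $d$ all have a constant margin. We therefore treat the solves as exact.

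\medskip\noindent\underline{Algorithm~\ref{alg:I}.} Subdivide each segment $[\ln w^j,\ln w^{j+1}]$ into pieces of length at most $k$. By Theorem~\ref{thm:I}, the refined sequence $w_t$ has $T_0+\tO(\sqrt m/k)=\tO(k^2)$ terms.

The matrices $M(w_t)$ are accessible through $A$, and their condition numbers are at most $2/\mu_0$. By Lemma~\ref{lem:compare}(i), we may apply Lemma~\ref{lem:inverse} to them with $\eta=1/4$. This makes $P(w_t)$ accessible. Lemma~\ref{lem:compare} gives $\|P(w_t)-P(w_{t^-})\|_F\le3\ell_tk$. So Lemma~\ref{lem:track} with $\gamma=\mu_0$ supplies the vectors $\tilde\sigma^j$. The final gradient is computed directly. The total cost is $\tO(\cT)$.

\medskip\noindent\underline{Algorithm~\ref{alg:II}.} Split the iterations into $O(L)$ epochs, in each of which $\mu\in(\bar\mu,2\bar\mu]$ for some $\bar\mu$. An epoch has $O(1/\theta)=\tO(k^2)$ iterations. We restart all the constructions at the beginning of each epoch, and we index its iterations by $t$. By \eqref{eq:move},
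\begin{equation}\label{eq:window}
\|\ln w_t-\ln w_{t^-}\|+\|\ln s_t-\ln s_{t^-}\|=O(\ell_tk),\qquad\dist(M_t,M_{t^-})=O(\sqrt{\bar\mu}\,\ell_tk).
\end{equation}

\smallskip\noindent\emph{(a) The matrix $C$.} By Theorem~\ref{thm:II}, $\tr M_t^{-1}=\sum_i\tau_i\le2m$ and $\|M_t\|=O(mL)$. Apply Lemma~\ref{lem:inverse} to $M_t$, with $\eta=\sqrt{\bar\mu}$ and $V=A$. We obtain $C_t$ as required in Step~1, together with $AC_tA^\top$, and
\begin{equation}\label{eq:Cmove}
\dist(C_t,C_{t^-})=\tO(\sqrt{\bar\mu}\,\ell_tk).
\end{equation}
We can now form $Q_t$, $H_t$ and $K_t:=K(w_t,s_t,C_t)$ in $O(m^2)$ operations per iteration.

\smallskip\noindent\emph{(b) The gradient.} Let $P_t:=P(w_t)$ and $\Delta_t:=(P_t-Q_t)/\sqrt{\bar\mu}$. Then $\Delta_t$ is accessible and $\|\Delta_t\|\le1$. Since $P_tQ_t=Q_tP_t=Q_t$,
\[
P_t=2Q_t-Q_t^2+\bar\mu\Delta_t^2.
\]
The diagonal of $2Q_t-Q_t^2$ costs $O(m^2)$ operations, so it remains to track $\Delta_t^2$.

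Apply Lemma~\ref{lem:compare}(ii) to $\Delta_t$ and $\Delta_{t^-}$. Then apply Lemma~\ref{lem:compare}(iii) to the pairs $(M_t^{-1},M_{t^-}^{-1})$ and $(C_t,C_{t^-})$. This gives
\[
\|\Delta_t-\Delta_{t^-}\|_F\le2\|\ln w_t-\ln w_{t^-}\|+\frac{\dist(M_t,M_{t^-})+2\dist(C_t,C_{t^-})}{\sqrt{\bar\mu}}=\tO(\ell_tk).
\]
The same bound, doubled, holds for $\Delta_t^2-\Delta_{t^-}^2$. Lemma~\ref{lem:track} with $\gamma=\theta/8$ therefore gives each $\sigma_i(w_t)$ within $\theta\bar\mu/8\le\theta w_is_i/4$. Dividing by $w_i$ gives $\tilde g$ as required in Step~1.

\smallskip\noindent\emph{(c) The inverse Newton matrix.} By Lemma~\ref{lem:stable}, \eqref{eq:window} and \eqref{eq:Cmove}, we have $\dist(K_t,K_{t^-})=\tO(\ell_tk)$. Moreover,
\[
\Pi_t=K_t^{-1}[\mu_t/w_t^2],\qquad\tfrac12I\preceq\Pi_t^{-1}\preceq(4/\mu_t+4\nu)I.
\]
With the bounds on $w$ in Theorem~\ref{thm:II}, this shows that $K_t$ has condition number $e^{O(L)}$. So Lemma~\ref{lem:inverse} with $\eta=1/4$ makes $\Pi_t$ accessible.

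The vector $\ln(\mu_t/w_t^2)$ moves by $O(k+\theta\sqrt m)=O(k)$ per iteration. Lemma~\ref{lem:compare}(ii)--(iii), with $V=I$ and $b=2$, then gives $\|\Pi_t-\Pi_{t^-}\|_F=\tO(\ell_tk)$. Hence Lemma~\ref{lem:track} with $\gamma=\delta/(256k^2)$ supplies $\widetilde\Pi_t$.

\smallskip\noindent\emph{(d) The step.} One product with $\Pi_t$ gives $\Phi(0)$. Lemma~\ref{lem:step} gives $z$, and a second product gives $h$. This costs $\tO(m^2)$ operations per iteration.

\medskip
Each epoch thus costs $\tO(\cT+k^2m^2)=\tO(\cT)$. Every randomized computation uses fresh samples, and its hypotheses hold whenever all the earlier ones have succeeded. A union bound gives the stated success probability. We abort if the operation budget is exceeded. The guarantee $G(x)\le\varepsilon$ is that of Theorem~\ref{thm:II}, and the bounds on $\cT$ were derived after \eqref{eq:T}. \qed

\appendix

\section{Proof of Lemma~\ref{lem:compare}}\label{app:compare}

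For (i), follow the path $d^{1-\lambda}d'^\lambda$. Along it, $M^{-1/2}\dot MM^{-1/2}=U^\top\Diag(\ln d'-\ln d)U$, where $U$ has orthonormal columns.

For (ii), we have $Z[d^-]=DZ[d]D$, where $D=\Diag(d^-/d)^{1/2}\preceq I$ and $\|I-D\|_F\le\frac12\|\ln d-\ln d'\|$.

For (iii), put $U:=\Diag(d^-)^{1/2}V(X+X')^{1/2}$, so that $\|U\|^2\le2b$. The matrix in question equals $UEU^\top$, where $E=(X+X')^{-1/2}(X-X')(X+X')^{-1/2}$. The eigenvalues of $E$ are $(1-\lambda)/(1+\lambda)$, where $\lambda$ runs over those of $X^{-1}X'$. Each is at most $\frac12|\ln\lambda|$ in absolute value. \qed

\section{Proof of Lemma~\ref{lem:inverse}}\label{app:inverse}

We use the following form of the range finder of~\cite{HMT}.

\begin{lemma}\label{lem:range}
Let $K\succ0$ have condition number $e^{O(L)}$. Let $E$ be self-adjoint for the inner product $x^\top Ky$, with at most $r$ eigenvalues of absolute value above $\alpha$. Let $\Omega$ be a standard Gaussian matrix with $r$ columns. Let $\mathcal R$ be the $K$-orthogonal projector onto the complement of the range of $E^q\Omega$. With high probability, $\|\mathcal RE\|_K\le e^{O(L)/q}\alpha$.
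\end{lemma}

\begin{proof}
In a $K$-orthonormal eigenbasis, write $E=\Diag(E_1,E_2)$, where $E_1$ has order $r$ and $\|E_2\|\le\alpha$. Split the rows of $\Omega$ accordingly into $\Omega_1$ and $\Omega_2$. The standard tail bounds for the extreme singular values of a Gaussian matrix give $\|\Omega_2\|\,\|\Omega_1^{-1}\|\le e^{O(L)}$ with high probability.

The projector $\mathcal R$ annihilates $E^q\Omega\Omega_1^{-1}$, whose two blocks are $E_1^q$ and $E_2^q\Omega_2\Omega_1^{-1}$. Hence $\|\mathcal RE^q\|\le\alpha^q(1+\|\Omega_2\Omega_1^{-1}\|)$. Finally, Jensen's inequality gives $\|Ex\|^q\le\|E^qx\|$ for every unit vector $x$. Applying this on the range of $\mathcal R$ gives $\|\mathcal RE\|^q\le\|\mathcal RE^q\|$.
\end{proof}

Let $\eta':=\eta/(3+3\log_2T)$, and set $C_0:=K_0^{-1}$. We show that the relative error of $C_t$ exceeds that of $C_{t^-}$ by at most $3\eta'$. All the errors are then at most $\eta$.

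Write $K=K_t$ and $C=C_{t^-}$, and let $\alpha\le\eta$ be the error of $C$. Choose $r=\tO(\ell_t^2k^2)$ with $r\ge\dist(K_t,K_{t^-})^2/\eta'^2$. If $r$ is at least the order of $K$, invert $K$ directly. Otherwise, all but $r$ eigenvalues of $K_{t^-}^{-1}K$ lie in $[e^{-\eta'},e^{\eta'}]$. By the Courant--Fischer theorem, $E:=I-CK$ has at most $r$ eigenvalues of absolute value above $\alpha+2\eta'$. Lemma~\ref{lem:range} with $q=O(L^2)$ gives $\|\mathcal RE\|_K\le\alpha+3\eta'$.

Let the columns of $U$ be a basis of the range of $E^q\Omega$, so that $\mathcal R=I-U(U^\top KU)^{-1}U^\top K$. Define
\[
C_t:=U(U^\top KU)^{-1}U^\top+\mathcal RC\mathcal R^\top.
\]
Since $\mathcal R^\top K=K\mathcal R$, we get $I-C_tK=\mathcal RE\mathcal R$. So the error of $C_t$ is at most $\alpha+3\eta'$.

The difference $C_t-C$ has rank at most $2r$, and it is available in factored form. Hence all but $2r$ eigenvalues of $C^{-1}C_t$ equal $1$. By Courant--Fischer, the ordered logarithms of its eigenvalues are within $3\eta$ of those of $K_{t^-}K_t^{-1}$. Therefore
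\[
\dist(C_t,C)\le\dist(K_t,K_{t^-})+3\eta\sqrt{2r}=\tO(\eta\ell_tk).
\]

Computing $C_t$ and updating $VC_tV^\top$ cost $\tO(\MM(\min\{m,\ell_t^2k^2\}))$ operations. At most $T/\ell=\tO(\sqrt m/(\ell k))$ indices have $\ell_t=\ell$. Summing over the powers of two $\ell$ gives $\tO(\cT)$. \qed

\section{Proof of Lemma~\ref{lem:track}}\label{app:track}

Compute $E_0$ directly. It suffices to estimate each difference $D:=E_t-E_{t^-}$ within $\gamma':=\gamma/(1+\log_2T)$ entrywise, and to add the estimate to $\widetilde E_{t^-}$.

Let $\phi=\tO(\ell_tk)$ bound $\|D\|_F$. Take $r:=\lceil c\phi\sqrt L/\gamma'\rceil=\tO(\ell_tk^3)$, where $c$ is a large constant. If $r\ge m$, compute $D$ directly. Otherwise, at most $r$ eigenvalues of $D$ exceed $\phi/\sqrt r$ in absolute value. Lemma~\ref{lem:range}, with $K=I$ and $q=O(L)$, gives an orthogonal projector $\mathcal R$ of corank at most $r$ with $\|\mathcal RD\|\le2\phi/\sqrt r$.

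Draw a fresh $m\times r$ matrix $\Sigma$ of independent random signs, and estimate $D$ by
\[
(I-\mathcal R)D+r^{-1}\mathcal RD\Sigma\Sigma^\top.
\]
The error in entry $(i,j)$ is $r^{-1}\sum_l\sum_{a\ne j}(\mathcal RD)_{ia}\Sigma_{al}\Sigma_{jl}$. Given row $j$ of $\Sigma$, this is a sum of independent signs whose squared coefficients add up to at most $\|\mathcal RD\|^2/r$. By Hoeffding's inequality, with high probability every error is $O(\phi\sqrt L/r)$, and hence at most $\gamma'$.

Step $t$ costs $\tO(\ell_t\,\MM(k^3))$ operations, and $\sum_t\ell_t=O(T\ln T)=\tO(k^2)$. The total is $\tO(\cT)$. \qed

\end{document}
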